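\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\title{Bogomolov's reconstruction problem for $p$-adic analytic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{thm}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\G}{\mathcal G}
\newcommand{\Oo}{\mathcal O}
\newcommand{\hO}{\widehat{\Omega}}
\newcommand{\hK}[1]{\widehat{#1^{*}}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Inn}{Inn}
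\DeclareMathOperator{\cd}{cd}

\begin{document}
\maketitle

\selectlanguage{french}
\begin{abstract}
Une extension valu\'ee compl\`ete de $\C_p$, de $p$-dimension cohomologique au moins trois, est d\'etermin\'ee par le plus grand pro-$p$-quotient nilpotent de classe deux de son groupe de Galois absolu. Il en va de m\^eme du compl\'et\'e, en une valuation d'Abhyankar, d'un corps de fonctions d'au moins deux variables sur $\C_p$. Pour ces corps, tout isomorphisme entre groupes de Galois absolus provient d'un isomorphisme de corps.
\end{abstract}

\selectlanguage{english}
\begin{abstract}
We prove that a complete valued extension of $\C_p$ of $p$-cohomological dimension at least three is determined by the maximal pro-$p$ quotient of nilpotency class two of its absolute Galois group. The same holds for the completion, at an Abhyankar valuation, of a function field in at least two variables over $\C_p$. This is a local form of Bogomolov's program. For these fields, every isomorphism of absolute Galois groups comes from an isomorphism of fields. No ramification filtration and no arithmetic ground field are used. The proof rests on the logarithmic derivative of Kummer classes and on a construction of places by plane affine geometry.
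\end{abstract}

\section{Introduction}

Let $p$ be a prime number. For a field $E$, we write $G_E$ for its absolute Galois group, $\G_E$ for the maximal pro-$p$ quotient of $G_E$, and
$$\G_E^{c} := \G_E/[\G_E,[\G_E,\G_E]]$$
for the maximal pro-$p$ quotient of class two. We set $\hK{E} := \varprojlim_n E^*/E^{*p^n}$. This group is written additively, and $[x]$ is the image in it of $x\in E^*$. Milnor's symbol extends to a pairing
$$\{\,,\}:\hK{E}\times\hK{E}\longrightarrow\varprojlim_n K_2(E)/p^n .$$
The notation $\mu_{p^\infty}\subset E$ means that $E$ contains a primitive $p^n$-th root of unity for every $n$.

By a \emph{$p$-adic analytic field} we mean an extension $K$ of $\Q_p$ that is complete for a real absolute value extending that of $\Q_p$. Its valuation ring is $\Oo_K$. Nothing is assumed about the value group or the residue field. The space $\Omega_{K/\Q}$ carries the K\"ahler seminorm (see \cite{Tem})
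$$\|\omega\| := \inf\Big\{\max_i|a_i| \;:\; \omega=\sum_i a_i\dlog b_i\Big\},\qquad \dlog b:=db/b .$$
We denote its separated completion by $\hO_K$, and we put $\rho(K):=\dim_K\hO_K$. For instance, $\rho(K)\geq2$ as soon as $K$ has two linearly independent continuous derivations.

Bogomolov proposed in \cite{Bog} to recover a function field of dimension at least two over an algebraically closed field from a pro-$\ell$ Galois group of class two. We consider the local form of this problem. Can the completion of such a field at one valuation be recovered from the corresponding decomposition group alone? More generally, which complete extensions of $\C_p$ are determined by their Galois groups? Our main result is the following.

\begin{thm}[Theorem \ref{class two}, Corollaries \ref{outer}, \ref{cd three} and \ref{abhyankar}]
Let $F$ and $K$ be $p$-adic analytic fields containing $\mu_{p^\infty}$. Assume that $\rho(K)\geq2$. Then every isomorphism $\G_F^c\to\G_K^c$ determines an isometric isomorphism of fields $F\to K$. Moreover, the natural maps
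$$\Isom(F,K)\to\Isom(\G_F,\G_K)/\Inn(\G_K),\qquad \Isom(F,K)\to\Isom(G_F,G_K)/\Inn(G_K)$$
are bijective. The hypothesis $\rho(K)\geq2$ holds in each of the following cases:
\begin{itemize}
\item $K$ contains $\C_p$ and $\cd_p(K)\geq3$;
\item $K$ is the completion, at an Abhyankar valuation, of a function field in at least two variables over a $p$-adic analytic field.
\end{itemize}
\end{thm}

Here is how this statement relates to the closest earlier work.
\begin{itemize}
\item Function fields of dimension at least two over $\overline{\F}_q$ were reconstructed from their pro-$\ell$ Galois groups of class two, for $\ell\nmid q$, by Bogomolov and Tschinkel \cite{BT2,BT3} and by Pop \cite{Pop}. See also Topaz \cite{Top} for the problem modulo $\ell$. These proofs are global: they assemble the field from its many divisorial valuations. A complete field offers no such family of valuations.
\item A finite extension of $\Q_p$ is in general not determined by its absolute Galois group \cite{JR}. Mochizuki \cite{Moc} showed that it is determined by this group together with its ramification filtration, and Hyeon \cite{Hye} treats filtered solvable quotients. Abrashkin \cite{Abr} obtained filtered statements for higher local fields. See Murotani \cite{Mur} for perfect residue fields. In all these works the valuation is discrete.
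\item Bogomolov and Tschinkel \cite{BT4}, then Cadoret and Pirutka \cite{CP}, recover function fields from the uncompleted groups $K_1$ and $K_2$. In that setting the multiplicative group of the field is part of the data. A Galois group provides only its completion.
\end{itemize}

\begin{rem}
The theorem is sharp in two respects. It fails for function fields in one variable over $\C_p$, where $\rho(K)=1$. It also fails if $\G^c$ is replaced by the abelianization of $\G$. Both examples are in section \ref{section examples}. Among the complete extensions of $\C_p$ with $\cd_p(K)\geq2$, the only ones that we do not treat are those with $\cd_p(K)=2$ and $\rho(K)=1$.
\end{rem}

The main theorem is deduced from a statement on symbols, which needs no roots of unity and in which one of the two fields is arbitrary. The map $\dlog$ extends to a homomorphism $\lambda:\hK{K}\to\hO_K$.

\begin{thm}[Theorem \ref{milnor}]
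Let $K$ be a $p$-adic analytic field with $\rho(K)\geq2$, and let $F$ be any field. Let $\alpha:\hK{F}\to\hK{K}$ be a group isomorphism such that $\{u,v\}=0$ if and only if $\{\alpha u,\alpha v\}=0$. Then there is a unique pair $(\sigma,\varepsilon)$, where $\sigma:F\to K\cup\{\infty\}$ is a place whose finite values are dense in $K$ and $\varepsilon\in K^*$, such that
$$\lambda(\alpha[x])=\varepsilon\dlog\sigma(x)\qquad\text{whenever }\sigma(x)\neq0,\infty .$$
If $F$ is a $p$-adic analytic field, then $\sigma$ is an isometric isomorphism $F\to K$.
\end{thm}

The proof uses two known ideas. The first is that a homomorphism from $F^*$ to a vector space that respects the Steinberg relation sends $a$, $b$ and $a+b$ to collinear points. Bogomolov and Tschinkel \cite{BT1,BT5} use this to detect valuations and field embeddings, and it is closely related to Ware's rigid elements \cite{War}. The second is the study of $p$-adic symbols through logarithmic differentials, as in Bloch and Kato \cite{BK}. We apply the first idea to $\lambda\circ\alpha$, whose target is a vector space over $K$ itself. The ratios in which the collinear points divide their segments are then elements of $K$, and Ceva's theorem shows that these ratios define a place.

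The paper is organized as follows. Section \ref{section places} is purely algebraic and constructs the place. In section \ref{section milnor} we check that this construction applies, and we prove the theorem on symbols. The Galois-theoretic statements are derived in section \ref{section galois}. Section \ref{section cd} compares $\rho(K)$ with the cohomological dimension. We finish in section \ref{section examples} with completions of function fields and with counterexamples.

\section{Places attached to the Steinberg relation}
\label{section places}

In this section $F$ is a field, $K$ is a field of characteristic zero, and $V$ is a $K$-vector space. We fix a group homomorphism $\Delta:F^*\to V$ such that
\begin{equation}
\label{steinberg}
\Delta x\text{ and }\Delta(1-x)\text{ are linearly dependent for all }x\in F\setminus\{0,1\}.
\end{equation}
Since $V$ is torsion-free, $\Delta(-1)=0$. Hence, if $\Delta x\neq0$, then $x\neq-1$, and there is a unique $t(x)\in K$ with
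$$\Delta(1+x)=t(x)\,\Delta x .$$
For such an $x$ we put
$$r(x):=\frac{t(x)}{1-t(x)}\in K\cup\{\infty\}.$$
Note that $r(x)\neq-1$. From $1+x^{-1}=(1+x)/x$ we get $t(x^{-1})=1-t(x)$, that is, $r(x^{-1})=r(x)^{-1}$. If $a,b\in F^*$ and $\Delta a\neq\Delta b$, then $a+b\neq0$ and
\begin{equation}
\label{segment}
\Delta(a+b)=\big(1-t(b/a)\big)\,\Delta a+t(b/a)\,\Delta b .
\end{equation}

\begin{lem}
\label{ceva}
Let $x,y\in F^*$ be such that $\Delta x$ and $\Delta y$ are linearly independent.
\begin{enumerate}
\item If $\{r(x),r(y)\}\neq\{0,\infty\}$, then $r(xy)=r(x)r(y)$.
\item If $r(x)$ and $r(y)$ are finite, then $\Delta(x+y)\neq0$ and $r(x+y)=r(x)+r(y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider $a_0,a_1,a_2\in F^*$ whose images under $\Delta$ are affinely independent, and put $s:=a_0+a_1+a_2$. Let $\{i,j,k\}=\{0,1,2\}$. By (\ref{segment}), the point $\Delta(a_i+a_j)$ lies on the line through $\Delta a_i$ and $\Delta a_j$, so it differs from $\Delta a_k$. Hence $s\neq0$, and $\Delta s$ lies on the line through $\Delta(a_i+a_j)$ and $\Delta a_k$.

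Write $\Delta s=\sum w_i\Delta a_i$ with $\sum w_i=1$. By what precedes, $(w_i,w_j)$ is a scalar multiple of $(1-t(a_j/a_i),\,t(a_j/a_i))$. We draw two conclusions. If $r(a_j/a_i)$ is finite, then $w_j=r(a_j/a_i)\,w_i$. If $w_i\neq0$, then $r(a_j/a_i)$ is finite.

For the first assertion, suppose to begin with that $r(x)$ and $r(y)$ are finite, and take $(a_0,a_1,a_2)=(1,x,xy)$. Then $w_1=r(x)w_0$ and $w_2=r(y)w_1$, which forces $w_0\neq0$. So $r(xy)$ is finite and equals $w_2/w_0=r(x)r(y)$. In the remaining cases $r(x)$ and $r(y)$ are both nonzero, and we apply this to $x^{-1}$ and $y^{-1}$.

For the second assertion, take $(a_0,a_1,a_2)=(1,x,y)$. Then $w_1=r(x)w_0$ and $w_2=r(y)w_0$, so $w_0\neq0$. The vector $\Delta(x+y)$ is an affine combination of $\Delta x$ and $\Delta y$. It is therefore nonzero, and the equality $\Delta s=t(x+y)\Delta(x+y)$ gives $t(x+y)=w_1+w_2$. Thus $r(x+y)=(w_1+w_2)/w_0=r(x)+r(y)$.
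\end{proof}

From now on we write
$$T:=\{x\in F^* : \Delta x\neq0\text{ and }r(x)\neq0,\infty\}.$$
This set is stable under inversion.

\begin{defi}
The homomorphism $\Delta$ is \emph{nondegenerate} if $\Delta(T)$ spans a subspace of dimension at least two.
\end{defi}

\begin{lem}
\label{general position}
If $\Delta$ is nondegenerate, then $\Delta(T)$ is not contained in a finite union of affine lines of $V$.
\end{lem}

\begin{proof}
Take $x,y\in T$ with independent images. By Lemma \ref{ceva} and induction, $xy^n\in T$ for all $n\geq1$. A second induction gives $x^my^n\in T$ for all $m,n\geq1$. In characteristic zero, finitely many lines cannot contain all the points $m\Delta x+n\Delta y$.
\end{proof}

\begin{prop}
\label{place}
If $\Delta$ is nondegenerate, there is a place $\sigma:F\to K\cup\{\infty\}$ such that $\sigma(x)=r(x)$ whenever $\Delta x\neq0$.
\end{prop}

\begin{proof}
All the auxiliary elements of $T$ chosen below exist by Lemma \ref{general position}.

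\emph{Definition of $\sigma$.} Put $\sigma(0):=0$. For $x\in F^*$, choose $w\in T$ with $\Delta w\notin K\Delta x$, and put
$$\sigma(x):=r(xw)/r(w).$$
If $\Delta x\neq0$, this equals $r(x)$ by Lemma \ref{ceva}. Suppose that $\Delta x=0$. For $w,w'\in T$ with independent images, the same lemma gives
$$r(xw)r(w')=r(xww')=r(xw')r(w),$$
so $w$ and $w'$ yield the same value. Any two elements of $T$ can be compared with a third in this way. Hence $\sigma$ is well defined. We have $\sigma(1)=1$, and using $w^{-1}$ in place of $w$ shows that $\sigma(x^{-1})=\sigma(x)^{-1}$.

\emph{Multiplicativity.} Let $x,y\in F^*$ with $\{\sigma(x),\sigma(y)\}\neq\{0,\infty\}$. Choose $w\in T$ with $\Delta w\notin K\Delta x$. Then choose $w'\in T$ such that
$$\Delta w'\notin K\Delta y\cup K\Delta w,\qquad\Delta(yw')\notin K\Delta(xw),\qquad\Delta(ww')\notin K\Delta(xy).$$
By Lemma \ref{ceva} we have $ww'\in T$ and
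$$\sigma(xy)=\frac{r(xw\cdot yw')}{r(ww')}=\frac{r(xw)\,r(yw')}{r(w)\,r(w')}=\sigma(x)\sigma(y).$$

\emph{Additivity.} Let $a,b\in F^*$ with $\sigma(a)$ and $\sigma(b)$ finite. Suppose first that $\Delta a\neq\Delta b$. Choose $w\in T$ with $\Delta w$ outside the line through $-\Delta a$ and $-\Delta b$. Then $\Delta(aw)$ and $\Delta(bw)$ are independent, so $\sigma(aw+bw)=\sigma(aw)+\sigma(bw)$ by Lemma \ref{ceva}. Dividing by $\sigma(w)$, we get $\sigma(a+b)=\sigma(a)+\sigma(b)$.

Suppose next that $\Delta a=\Delta b$. Choose $c\in T$ with $\Delta c\neq\Delta b$, and also with $\Delta c\neq\Delta(a+b)$ if $a+b\neq0$. Since $\sigma(c/b)\neq0$, we have $t(c/b)\neq0$. So (\ref{segment}) shows that $\Delta(b+c)\neq\Delta b=\Delta a$. Two applications of the first case give
\begin{equation}
\label{three terms}
\sigma(a+b+c)=\sigma(a)+\sigma(b)+\sigma(c).
\end{equation}
If $a+b=0$, this says that $\sigma(a)+\sigma(b)=0$, as required. Assume that $a+b\neq0$. If $\sigma(a+b)$ were infinite, the element $z:=c/(a+b)$ would satisfy $\sigma(z)=0$ and $\Delta z\neq\Delta1$. The first case would give $\sigma(1+z)=1$, hence $\sigma(a+b+c)=\infty$, contradicting (\ref{three terms}). So $\sigma(a+b)$ is finite. The first case now gives $\sigma(a+b+c)=\sigma(a+b)+\sigma(c)$, and we conclude by (\ref{three terms}).

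Finally, $\sigma(-1)$ is finite because it equals its own inverse. Thus $\Oo_\sigma:=\{x:\sigma(x)\neq\infty\}$ is a subring of $F$ on which $\sigma$ is a ring homomorphism, and $\sigma(x^{-1})=0$ for $x\notin\Oo_\sigma$. This means that $\sigma$ is a place.
\end{proof}

\begin{cor}
\label{derivation}
In the situation of Proposition \ref{place}, let $k$ be the subfield $\sigma(\Oo_\sigma)$ of $K$. There is a derivation $\partial:k\to V$ such that
$$\Delta x=\partial(\sigma(x))/\sigma(x)\qquad\text{for all }x\in\Oo_\sigma^* .$$
\end{cor}

\begin{proof}
If $\sigma(x)=1$, then $\Delta x=0$, since otherwise $r(-x)=\sigma(-x)=-1$. We may therefore define $\partial$ by $\partial0:=0$ and $\partial(\sigma(x)):=\sigma(x)\Delta x$ for $x\in\Oo_\sigma^*$. This map satisfies the Leibniz rule, and $\partial(-a)=-\partial a$.

We claim that $\partial(1+a)=\partial a$ for all $a\in k$. This is clear if both sides vanish, in particular for $a=0,-1$. If $\partial a\neq0$ and $a=\sigma(x)$, then $t(x)=a/(1+a)$, which is the claim. If $\partial(1+a)\neq0$, we apply the previous sentence to $-(1+a)$. For $b\neq0$ we then obtain
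$$\partial(a+b)=(1+a/b)\,\partial b+b\,\partial(a/b)=\partial b+\partial a .\qedhere$$
\end{proof}

\section{Reconstruction from symbols}
\label{section milnor}

Our aim is to apply Proposition \ref{place} with $V=\hO_K$. We first collect what is needed about this space.

\subsection{Completed differentials}

Let $K$ be a $p$-adic analytic field. All norms are ultrametric. Over a complete non-archimedean field, finite-dimensional subspaces of a normed space are closed. The tensor product of two normed spaces is again a normed space for
$$\|\xi\|:=\inf\Big\{\max_i\|v_i\|\,\|v_i'\| \;:\; \xi=\sum_i v_i\otimes v_i'\Big\}$$
(see \cite{Sch}, \S4 and Proposition 17.4).

The derivation $d:K\to\hO_K$ satisfies $\|da\|\leq|a|$. It is therefore continuous and vanishes on $\Q_p$. Its image spans a dense subspace. Any derivation $D$ from $K$ to a $K$-Banach space that satisfies a bound $\|Da\|\leq c|a|$ factors through a continuous linear map on $\hO_K$. The homomorphism $\dlog$ takes its values in the unit ball of $\hO_K$, which is $p$-adically complete. So it extends to a $\Z_p$-linear map
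$$\lambda:\hK{K}\to\hO_K,\qquad\|\lambda(u)\|\leq1 .$$

\begin{lem}
\label{finite}
For a finite extension $L/K$, the natural map $\hO_K\otimes_KL\to\hO_L$ is injective. In particular $\rho(L)\geq\rho(K)$.
\end{lem}

\begin{proof}
Let $(e_i)$ be a basis of $L$ over $K$. The absolute value of $L$ is equivalent to the maximum norm in this basis, so $\hO_K\otimes_KL$ is an $L$-Banach space. As $L/K$ is separable, $d$ extends to a derivation $D:L\to\hO_K\otimes_KL$. The formula
$$D\Big(\sum a_ie_i\Big)=\sum\,(da_i\otimes e_i+a_iDe_i)$$
gives a bound $\|Da\|\leq c|a|$. The resulting map $\hO_L\to\hO_K\otimes_KL$ is a left inverse of the natural map, as one checks on the elements $da\otimes1$.
\end{proof}

\begin{lem}
\label{closed}
Let $a\in K$ and $\omega\in\hO_K$. If $\omega$ and $a\omega$ both lie in the image of $\lambda$, then $da$ and $\omega$ are linearly dependent.
\end{lem}

\begin{proof}
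Let $W$ be the completion of $\hO_K\otimes_K\hO_K$, and write $\eta\wedge\eta':=\eta\otimes\eta'-\eta'\otimes\eta\in W$. This element vanishes exactly when $\eta$ and $\eta'$ are dependent. The exterior derivative gives an additive map
$$\Omega_{K/\Q}\to W,\qquad\sum a_i\dlog b_i\mapsto\sum da_i\wedge\dlog b_i ,$$
which does not increase seminorms. It extends by continuity to a map $d:\hO_K\to W$. This extension satisfies $d(a\eta)=da\wedge\eta+a\,d\eta$. It vanishes on the closure of $\dlog(K^*)$, which contains the image of $\lambda$. Hence $da\wedge\omega=d(a\omega)-a\,d\omega=0$.
\end{proof}

The next lemma will be used three times, with three choices of the field $K_0$.

\begin{lem}
\label{transport}
Let $E$ be a field, $K_0$ a closed subfield of $K$, and $V$ a normed $K_0$-vector space. Let $f:\hK{E}\to V$ be an additive map with bounded image. Assume that $f[x]$ and $f[1-x]$ are dependent over $K_0$ for all $x\in E\setminus\{0,1\}$. Then $f(u)$ and $f(v)$ are dependent over $K_0$ for all $u,v\in\hK{E}$ with $\{u,v\}=0$.
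\end{lem}

\begin{proof}
Put $s(u,v):=f(u)\otimes f(v)-f(v)\otimes f(u)\in V\otimes_{K_0}V$. This pairing is biadditive. Its values lie in a ball of some radius $c$ centered at $0$, and this ball is a subgroup. By hypothesis, $s$ induces a homomorphism from $K_2(E)$ to this ball.

For each $n$, write $u=[x_n]+p^nu_n$ and $v=[y_n]+p^nv_n$, with $x_n,y_n\in E^*$ and $u_n,v_n\in\hK{E}$. If $\{u,v\}=0$, then $\{x_n,y_n\}\in p^nK_2(E)$, and therefore $\|s(u,v)\|\leq c|p|^n$. As $n$ is arbitrary, $s(u,v)=0$.
\end{proof}

\subsection{The reconstruction theorem}

\begin{theo}
\label{milnor}
Let $K$ be a $p$-adic analytic field with $\rho(K)\geq2$, and let $F$ be any field. Let $\alpha:\hK{F}\to\hK{K}$ be a group isomorphism such that $\{u,v\}=0$ if and only if $\{\alpha u,\alpha v\}=0$.
\begin{enumerate}
\item There is a unique pair $(\sigma,\varepsilon)$, where $\sigma:F\to K\cup\{\infty\}$ is a place whose finite values are dense in $K$ and $\varepsilon\in K^*$, such that
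\begin{equation}
\label{formula}
\lambda(\alpha[x])=\varepsilon\dlog\sigma(x)\qquad\text{whenever }\sigma(x)\neq0,\infty .
\end{equation}
\item If $F$ is a $p$-adic analytic field, then $\sigma$ is an isometric isomorphism $F\to K$.
\end{enumerate}
\end{theo}

\begin{proof}
Define $\Delta:F^*\to\hO_K$ by $\Delta x:=\lambda(\alpha[x])$, so that $\|\Delta x\|\leq1$. Lemma \ref{transport} applies to $E=K_0=K$ and $f=\lambda$. Since $\{\alpha[x],\alpha[1-x]\}=0$, it shows that $\Delta$ satisfies (\ref{steinberg}). We use the notation $t$, $r$, $T$ of section \ref{section places}.

For $y\in K\setminus\{0,1\}$, put $u_y:=\alpha^{-1}[y]$ and $v_y:=\alpha^{-1}[1-y]$. Then
\begin{equation}
\label{pairs}
\{u_y,v_y\}=0,\qquad\lambda(\alpha u_y)=\frac{dy}{y},\qquad\lambda(\alpha v_y)=\frac{dy}{y-1}.
\end{equation}

\emph{Step 1: $\Delta$ is nondegenerate.} Suppose on the contrary that $\Delta(T)$ lies in a one-dimensional $K$-subspace $\ell$ of $\hO_K$. As $\ell$ is closed, $\hO_K/\ell$ is a normed space. Let $f:\hK{F}\to\hO_K/\ell$ be the map induced by $\lambda\circ\alpha$.

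Let $x\in F\setminus\{0,1\}$ with $f[x]\neq0$. Then $\Delta(-x)\notin\ell$, so $-x\notin T$ and $t(-x)\in\{0,1\}$. Hence $f[1-x]$ equals $0$ or $f[x]$. Lemma \ref{transport} therefore applies to $f$, with $E=F$ and $K_0=\Q_p$.

Since $\rho(K)\geq2$, there is $y\in K$ with $dy\notin\ell$. By (\ref{pairs}) and the lemma, $y/(y-1)\in\Q_p$. So $y\in\Q_p$ and $dy=0$, a contradiction.

Proposition \ref{place} and Corollary \ref{derivation} now provide a place $\sigma$, the field $k=\sigma(\Oo_\sigma)\subset K$, and a derivation $\partial:k\to\hO_K$.

\emph{Step 2: $k$ is dense in $K$.} Let $K_0$ be the closure of $k$. When $\Delta x\neq0$, the scalar $t(x)$ is $1$ or $\sigma(x)/(1+\sigma(x))$, so it lies in $K_0$. Lemma \ref{transport} thus applies to $f=\lambda\circ\alpha$, with $\hO_K$ viewed as a $K_0$-space. By (\ref{pairs}), every $y\in K$ with $dy\neq0$ belongs to $K_0$. These elements form the complement of a proper additive subgroup of $K$, so they generate $K$. Hence $K_0=K$.

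\emph{Step 3: formula (\ref{formula}).} Let $a\in k$ with $da\neq0$. The forms
$$\omega:=\frac{\partial a}{a}\qquad\text{and}\qquad\frac{a}{1+a}\,\omega=\frac{\partial(1+a)}{1+a}$$
are values of $\Delta$, so they lie in the image of $\lambda$. We have $d(a/(1+a))=da/(1+a)^2$. So Lemma \ref{closed} gives $\partial a=\varepsilon(a)\,da$ for a unique $\varepsilon(a)\in K$.

If $da$ and $db$ are independent, the additivity of $d$ and $\partial$ gives $\varepsilon(a)=\varepsilon(a+b)=\varepsilon(b)$. By Step 2, $d(k)$ spans a space of dimension at least two. So any two elements with nonzero differentials can be compared with a third, and $\varepsilon(a)$ is a constant $\varepsilon$. The elements with $da\neq0$ generate the additive group of $k$, whence $\partial=\varepsilon d$ on $k$. This is (\ref{formula}). We have $\varepsilon\neq0$ because $T$ is a nonempty subset of $\Oo_\sigma^*$.

\emph{Step 4: uniqueness.} Let $(\sigma',\varepsilon')$ be a second such pair. Take $x\in\Oo_{\sigma'}$ with $d\sigma'(x)\neq0$. Applying (\ref{formula}) for this pair to $x$ and $1+x$, we find $\Delta x\neq0$ and $r(x)=\sigma'(x)$. So $\sigma(x)=\sigma'(x)$. By density such elements $x$ exist, and they then generate the additive group of $\Oo_{\sigma'}$. Thus $\sigma=\sigma'$ on $\Oo_{\sigma'}$, and also outside it by taking inverses. It follows that $\varepsilon=\varepsilon'$.

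\emph{Step 5: the case where $F$ is a $p$-adic analytic field.} The ring
$$R:=\{x\in\Oo_\sigma:|\sigma(x)|\leq1\}$$
is a valuation ring of $F$, and it does not contain $1/p$. We claim that $R\subset\Oo_F$.

Suppose not. Since $\Oo_F$ has rank one, it is a maximal proper subring of $F$, so the valuation rings $R$ and $\Oo_F$ are independent. Fix $x_0\in T$ and $n\geq1$ with $|p|^n<\|\Delta x_0\|$. The subgroup $F^{*p^n}$ is open in $F^*$. By the approximation theorem for independent valuations (\cite{EP}, Theorem 2.4.1), there is $x\in x_0F^{*p^n}$ with $1+x\in p^nR$.

The first condition gives $\|\Delta x\|=\|\Delta x_0\|$, and in particular $\Delta x\neq0$. The second gives $|1+\sigma(x)|\leq|p|^n$ and $|\sigma(x)|=1$. Since $r(x)=\sigma(x)$, we have
$$\sigma(x)\,\Delta x=(1+\sigma(x))\,\Delta(1+x).$$
Taking norms yields $\|\Delta x_0\|\leq|p|^n$. This contradiction proves the claim.

The subrings of $F$ that contain $R$ are totally ordered by inclusion. Both $\Oo_F$ and $\Oo_\sigma$ are among them, and $1/p\in\Oo_\sigma\setminus\Oo_F$. So $\Oo_\sigma$ strictly contains $\Oo_F$, that is, $\Oo_\sigma=F$. Thus $\sigma$ is a field embedding. Then $R$ has rank one, so $R=\Oo_F$. As $\sigma(p)=p$, the embedding $\sigma$ is an isometry. Its image is complete and dense in $K$, hence equal to $K$.
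\end{proof}

\begin{rem}
Formula (\ref{formula}) describes $\alpha$ only modulo the kernel of $\lambda$. We do not claim that $\alpha$ itself is a multiple of the map induced by $\sigma$. For the full Galois groups, Theorem \ref{isom} below leaves no such ambiguity.
\end{rem}

\section{Reconstruction from Galois groups}
\label{section galois}

\subsection{The quotient of class two}

Let $E$ be a field containing $\mu_{p^\infty}$, and fix a generator of $\Z_p(1)$. Kummer theory then identifies $\hK{E}$ with the group $\Hom(\G_E^c,\Z_p)$ of continuous homomorphisms. Let $U_n$ be the group of upper unitriangular $3\times3$ matrices over $\Z/p^n$. It maps onto $(\Z/p^n)^2$ by taking the two entries just above the diagonal.

\begin{lem}
\label{heisenberg}
For $u,v\in\hK{E}$, we have $\{u,v\}=0$ if and only if, for every $n$, the homomorphism $(u,v):\G_E^c\to(\Z/p^n)^2$ lifts to $U_n$.
\end{lem}

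\begin{proof}
By the Merkurjev--Suslin theorem \cite{MS}, the cup product induces an isomorphism
$$K_2(E)/p^n\cong H^2(E,\mu_{p^n}^{\otimes2})=H^2(G_E,\Z/p^n).$$
The class of the central extension $U_n$ of $(\Z/p^n)^2$ is the cup product of the two projections. So $\{u,v\}$ vanishes modulo $p^n$ exactly when $(u,v)$ lifts to a homomorphism $G_E\to U_n$. Any such lift factors through $\G_E^c$, because $U_n$ is a $p$-group of class two.
\end{proof}

\begin{theo}
\label{class two}
Let $K$ be a $p$-adic analytic field with $\mu_{p^\infty}\subset K$ and $\rho(K)\geq2$. Let $F$ be any field containing $\mu_{p^\infty}$. Every isomorphism $\varphi:\G_F^c\to\G_K^c$ canonically determines a place $\sigma_\varphi:F\to K\cup\{\infty\}$ whose finite values are dense in $K$. If $F$ is a $p$-adic analytic field, then $\sigma_\varphi$ is an isometric isomorphism. If $\varphi$ is induced by a field isomorphism $\tau:F\to K$, then $\sigma_\varphi=\tau$.
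\end{theo}

\begin{proof}
By Lemma \ref{heisenberg}, the isomorphism $\alpha:u\mapsto u\circ\varphi^{-1}$ satisfies the hypothesis of Theorem \ref{milnor}. Let $\sigma_\varphi$ be the resulting place. Changing the generators of $\Z_p(1)$ multiplies $\alpha$ by an element of $\Z_p^*$, which affects only $\varepsilon$. If $\varphi$ is induced by $\tau$, there is $e\in\Z_p^*$ with $\alpha[x]=e[\tau x]$ for all $x\in F^*$. The pair $(\tau,e)$ then satisfies (\ref{formula}), so $\sigma_\varphi=\tau$.
\end{proof}

\begin{rem}
For a general field $F$, one cannot expect more than a place with dense image. A dense henselian subfield of $K$ has the same absolute Galois group as $K$, and so does the field $K((t^{\Q}))$ of Hahn series.
\end{rem}

\subsection{A variant: $p$-closed extensions}

A field is \emph{$p$-closed} if it has no cyclic extension of degree $p$. An algebraic closure and a maximal pro-$p$ extension are examples.

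\begin{theo}
\label{isom}
Let $F$ and $K$ be $p$-adic analytic fields containing $\mu_{p^\infty}$, with $\rho(K)\geq2$. Let $\widetilde F/F$ and $\widetilde K/K$ be Galois extensions, with $\widetilde F$ and $\widetilde K$ both $p$-closed. For every isomorphism $\varphi:\Gal(\widetilde F/F)\to\Gal(\widetilde K/K)$, there is a unique field isomorphism $\widetilde\sigma:\widetilde F\to\widetilde K$ such that
$$\varphi(g)=\widetilde\sigma g\widetilde\sigma^{-1}\qquad\text{for all }g\in\Gal(\widetilde F/F).$$
It is an isometry, and it maps $F$ onto $K$.
\end{theo}

\begin{proof}
Let $N$ be an open normal subgroup of $\Gal(\widetilde F/F)$. Let $M$ and $L$ be the fixed fields of $N$ and $\varphi(N)$. They are $p$-adic analytic fields, and $\rho(L)\geq2$ by Lemma \ref{finite}. Since $\widetilde F$ and $\widetilde K$ are $p$-closed, $\G_M^c$ and $\G_L^c$ are the maximal pro-$p$ quotients of class two of $N$ and $\varphi(N)$.

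Fix generators of $\Z_p(1)$ over $F$ and over $K$. As in the proof of Theorem \ref{class two}, we obtain an isomorphism $\alpha_M:\hK{M}\to\hK{L}$ and a pair $(\sigma_M,\varepsilon_M)$ satisfying (\ref{formula}). Here $\sigma_M:M\to L$ is an isometric isomorphism.

Let $g\in\Gal(\widetilde F/F)$. The Kummer isomorphisms are equivariant, so $\alpha_M\circ g=\varphi(g)\circ\alpha_M$. The isometry $\varphi(g)$ of $L$ acts semilinearly on $\hO_L$, and this action commutes with $\lambda$. Hence the pair $(\varphi(g)^{-1}\sigma_Mg,\ \varphi(g)^{-1}\varepsilon_M)$ also satisfies (\ref{formula}). By uniqueness, $\sigma_Mg=\varphi(g)\sigma_M$.

Let $M\subset M'$ and $L\subset L'$ be the fields attached to a smaller open normal subgroup. The maps $\alpha_M$ and $\alpha_{M'}$ are compatible, and $\hO_L\to\hO_{L'}$ is injective by Lemma \ref{finite}. Take $x\in M$ with $d\sigma_M(x)\neq0$. Then $\Delta x$ is nonzero at both levels, and $r(x)$ has the same value at both. So $\sigma_{M'}(x)=\sigma_M(x)$. Such elements generate the additive group of $M$, hence $\sigma_{M'}$ extends $\sigma_M$. The union of the maps $\sigma_M$ is the required isomorphism.

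Finally, let $\tau:\widetilde F\to\widetilde K$ be any field isomorphism inducing $\varphi$. It maps each $M$ onto the corresponding $L$. By the last assertion of Theorem \ref{class two}, its restriction to $M$ is $\sigma_M$.
\end{proof}

\begin{cor}
\label{outer}
For $F$ and $K$ as in Theorem \ref{isom}, the natural maps
$$\Isom(F,K)\to\Isom(\G_F,\G_K)/\Inn(\G_K),\qquad \Isom(F,K)\to\Isom(G_F,G_K)/\Inn(G_K)$$
are bijective. In particular $\mathrm{Aut}(K)\cong\mathrm{Out}(\G_K)\cong\mathrm{Out}(G_K)$.
\end{cor}

\begin{proof}
Take for $\widetilde F$ and $\widetilde K$ the maximal pro-$p$ extensions, or else algebraic closures. Every isomorphism $F\to K$ extends to these fields, and its extensions form a single orbit under $\Gal(\widetilde K/K)$. The result follows from Theorem \ref{isom}.
\end{proof}

\section{Fields of cohomological dimension at least three}
\label{section cd}

We now show that, over $\C_p$, the condition $\rho(K)\geq2$ follows from a condition on the Galois group alone. We use the following published results.
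\begin{itemize}
\item[(a)] If $C\subset E$ is an extension of valued fields and $C$ is algebraically closed, then $\Omega_{\Oo_E/\Oo_C}$ is torsion-free (\cite{GR}, Theorem 6.5.20).
\item[(b)] If a $p$-adic analytic field $P$ is deeply ramified, which means that $\Omega_{\Oo_{\overline P}/\Oo_P}=0$, then it is perfectoid (\cite{GR}, Proposition 6.6.6; see also \cite{Sz}, \S3).
\item[(c)] A perfectoid field $P$ has the same absolute Galois group as its tilt (\cite{Sz}, Theorem 3.7). The tilt has characteristic $p$, so $\cd_p(P)\leq1$ (\cite{Ser}, II.2.2).
\end{itemize}

\begin{lem}
\label{perfectoid}
Let $P$ be a $p$-adic analytic field containing $\C_p$. If $\hO_P=0$, then $\cd_p(P)\leq1$.
\end{lem}

\begin{proof}
By (a), the module $N:=\Omega_{\Oo_P/\Oo_{\C_p}}$ embeds in $N[1/p]=\Omega_{P/\C_p}$. Let $x\in\Oo_P$. The element $dx$ of $\Omega_{P/\Q}$ has seminorm zero, so we can write $dx=\sum a_i\,db_i/b_i$ with $|a_i|\leq|p|^2$. After multiplying each $b_i$ by a power of $p$, we may assume that $|p|<|b_i|\leq1$. Then $a_i/b_i\in p\Oo_P$, and hence $dx\in pN$. Thus $N=pN$, that is, $N=\Omega_{P/\C_p}$.

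It follows that $\Oo_{\overline P}\otimes_{\Oo_P}N$ maps onto $\overline P\otimes_P\Omega_{P/\C_p}=\Omega_{\overline P/\C_p}$. By (a) again, the module $\Omega_{\Oo_{\overline P}/\Oo_{\C_p}}$ embeds in this space. So $\Oo_{\overline P}\otimes_{\Oo_P}N$ also maps onto this module. The cokernel of this last map is $\Omega_{\Oo_{\overline P}/\Oo_P}$, which is therefore zero. We conclude by (b) and (c).
\end{proof}

\begin{prop}
\label{cd bound}
Every $p$-adic analytic field $K$ containing $\C_p$ satisfies $\cd_p(K)\leq\rho(K)+1$.
\end{prop}

\begin{proof}
We may assume that $m:=\rho(K)$ is finite. Choose $t_1,\dots,t_m\in K^*$ such that the $\dlog t_i$ form a basis of $\hO_K$. Let $K_\infty$ be the field obtained by adjoining to $K$ all $p$-power roots of the $t_i$, and let $P$ be its completion.

In $\hO_P$ we have $\dlog t_i=p^n\dlog t_i^{1/p^n}$. This element has norm at most $|p|^n$ for every $n$, so it is zero. Hence the map $\hO_K\to\hO_P$ is zero, and $d:P\to\hO_P$ vanishes on $K$. It then vanishes on the algebraic extension $K_\infty$, and on $P$ by continuity. So $\hO_P=0$.

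The henselian field $K_\infty$ has the same absolute Galois group as $P$. Lemma \ref{perfectoid} therefore gives $\cd_p(K_\infty)\leq1$. The group $\Gal(K_\infty/K)$ is a closed subgroup of $\Z_p^m$, so its cohomological dimension is at most $m$. By \cite{Ser}, I.3.3, we get $\cd_p(K)\leq m+1$.
\end{proof}

\begin{cor}
\label{cd three}
Let $K$ be a $p$-adic analytic field containing $\C_p$, with $\cd_p(K)\geq3$. Then $\rho(K)\geq2$. Consequently Theorems \ref{milnor}, \ref{class two} and \ref{isom} apply to $K$. \qed
\end{cor}

\section{Completions of function fields}
\label{section examples}

Let $C$ be a $p$-adic analytic field, and let $\mathcal F/C$ be a finitely generated extension of transcendence degree $m$. Consider a real valuation $v$ of $\mathcal F$ extending that of $C$. It is called an \emph{Abhyankar valuation} if $m$ is the sum of the transcendence degree of the residue extension and of the rational rank of $v(\mathcal F^*)/v(C^*)$. Gauss valuations and their extensions to finite extensions are the basic examples.

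\begin{cor}
\label{abhyankar}
Let $K$ be the completion of $\mathcal F$ at an Abhyankar valuation $v$. Then $\rho(K)\geq m$. Suppose moreover that $m\geq2$ and $\mu_{p^\infty}\subset C$. Then, among the $p$-adic analytic fields containing $\mu_{p^\infty}$, the valued field $K$ is determined by the maximal pro-$p$ quotient of class two of a decomposition group of $v$ in $G_{\mathcal F}$.
\end{cor}

\begin{proof}
Lift a transcendence basis of the residue extension and a basis of $(v(\mathcal F^*)/v(C^*))\otimes\Q$ formed of values of $v$. This gives a transcendence basis $t_1,\dots,t_m$ of $\mathcal F/C$ such that
$$\Big|\sum_Ia_It^I\Big|=\max_I|a_I|\,|t^I|$$
for every polynomial over $C$. The derivations $D_i:=t_i\,\partial/\partial t_i$ satisfy $|D_if|\leq|f|$ for polynomials $f$, hence for rational functions. They extend to the completion $K_1$ of $C(t_1,\dots,t_m)$, with the same bound. Since $D_it_j=\delta_{ij}t_j$, the $dt_i$ are independent in $\hO_{K_1}$.

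The extension $K/K_1$ is finite, so $\rho(K)\geq m$ by Lemma \ref{finite}. A decomposition group of $v$ is isomorphic to $G_K$, and Theorem \ref{class two} gives the last assertion.
\end{proof}

\noindent\textbf{Examples.} Let $K_m$ be the completion of $\C_p(t_1,\dots,t_m)$ for the Gauss norm, with $m\geq1$. Let $K$ be a finite unramified extension of $K_m$. Its residue field $\kappa$ can be any function field in $m$ variables over $\overline{\F}_p$. The group $K^*/K^{*p}$ is countable, because $K$ has a countable dense subset and $K^{*p}$ is open. It is infinite, because it maps onto $\kappa^*/\kappa^{*p}$.
\begin{itemize}
\item For $m\geq2$, the group $\G_K^c$ determines $K$, and with it the field $\kappa$.
\item For $m=1$ we have $\rho(K)=1$. The group $G_K$ is a closed subgroup of $G_{\C_p(t_1)}$, so $\cd_p(K)\leq1$ by Tsen's theorem. Hence $\G_K$ is a free pro-$p$ group of countably infinite rank, whatever the genus of $\kappa$. So the hypothesis $\rho(K)\geq2$ of Theorem \ref{class two} cannot be weakened to $\rho(K)\geq1$.
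\item For every $m$, the abelianization of $\G_K$ is the Pontryagin dual of $K^*\otimes\Q_p/\Z_p$. This is a divisible $p$-primary group whose $p$-torsion is $K^*/K^{*p}$. The abelianization is therefore a countably infinite product of copies of $\Z_p$, for all these fields $K$. So the quotient of class two cannot be replaced by the abelian quotient.
\end{itemize}

\end{document}
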